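\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\resx}{\widetilde{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title{The eight families of Artin--Mumford sextic double solids}
\author{Claude}
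\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study sextic double solids with terminal singularities whose resolutions
have torsion in the third integral cohomology group. Kuznetsova showed that
the nodal ones with $2$-torsion lie in four families. We treat all primes and
all terminal singularities, and prove that the closure of the locus with
torsion has exactly eight irreducible components. Four of them are
Kuznetsova's, three carry $3$-torsion, and one carries $5$-torsion.
\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers. The torsion subgroup of $H^3(M,\Z)$ is a
stable birational invariant of a smooth projective variety $M$. M.\,Artin and
D.\,Mumford \cite{AM} used it to show that certain nodal quartic double solids
are not stably rational, and S.\,Endrass \cite{En} proved that no other nodal
quartic double solid has $2$-torsion. For sextic double solids, examples with
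35 and 31 nodes were found in \cite{IKP} and \cite{Be2}, and A.\,Kuznetsova
\cite{Ku} found all nodal families with $2$-torsion. The purpose of this paper
is to complete that classification.

\begin{notation}
Let $B\subset\p^3$ be a sextic surface and $X$ the double cover of $\p^3$
branched along $B$. We write $H=-K_X$ for the pull-back of a plane, $U$ for the
smooth locus of $X$, and $\resx$ for a resolution. Let $T(\resx)$ be the
torsion subgroup of $H^3(\resx,\Z)$, and $T_p(\resx)$ its subgroup killed by a
prime $p$. The \emph{defect} of $B$ is $d=\operatorname{rk}\Cl(X)-1$.
\end{notation}

\begin{theorem}[{\cite[Theorem 1.12, Proposition 1.13]{Ku}}]\label{Kuz}
If $B$ is nodal and $T_2(\resx)\ne0$, then $B$ is the degeneracy locus of a
symmetric morphism $\E^\vee(-6-\delta)\to\E$, where $(\E,\delta)$ is one of
\[
(\OO(-3)^{\oplus3}\oplus\OO(-2),1),\quad(\OO(-2)^{\oplus3},0),\quad
(\OO(-3)^{\oplus6},1),\quad(\Omega^1(-1)\oplus\OO(-2),0).
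\]
A general surface of each type has respectively $31$, $32$, $35$ or $40$
nodes, which form its only non-empty even set, and it has $T_2(\resx)\neq0$.
\end{theorem}

Let $\ZZ_{31},\ZZ_{32},\ZZ_{35},\ZZ_{40}$ be the closures of these families in
the space of sextics. Theorem~\ref{Kuz} leaves aside odd primes and
singularities other than nodes. The introduction of \cite{Ku} asserts that odd
torsion cannot occur on such double covers. However, the transfer map controls
only the classes invariant under the covering involution, and odd torsion does
occur. Consider the following smooth Fano threefolds $V$ and smooth curves
$\Gamma\subset V$.
\begin{equation}\label{table1}
\begin{array}{c|l|c|c|c|c}
&V&\deg\Gamma&g(\Gamma)&p&n\\\hline
\ZZ_{42}&\text{quartic double solid}&3&0&3&42\\
\ZZ'_{42}&\p^3&10&10&3&42\\
\ZZ_{45}&\text{cubic threefold}&6&2&3&45\\
\ZZ_{50}&\text{intersection of two quadrics}&7&0&5&50
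\end{array}
\end{equation}

\begin{proposition}\label{examples}
For each row of \eqref{table1} there is a pair $(V,\Gamma)$ such that the blow
up of $V$ along $\Gamma$ is a small resolution of a sextic double solid with
$n+1$ nodes. Exactly one of the contracted curves has degree $p$ in $V$.
Smoothing the corresponding node and keeping the others gives an $n$-nodal
sextic with $d=0$ and $T(\resx)\cong\Z/p$. The irreducible component of the
variety of $n$-nodal sextics which contains it depends only on the row.
\end{proposition}

We denote the closures of these components as in the first column of
\eqref{table1}. Our main result says that the list is now complete.

\begin{theorem}\label{Result}
Let $X$ be a sextic double solid with terminal singularities, and let $p$ be a
prime with $T_p(\resx)\ne0$. Then one of the following holds:
\begin{enumerate}
\item $p=2$ and $B$ lies in $\ZZ_{31}$, $\ZZ_{32}$, $\ZZ_{35}$ or $\ZZ_{40}$;
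\item $p=3$ and $B$ lies in $\ZZ_{42}$, $\ZZ'_{42}$ or $\ZZ_{45}$;
\item $p=5$ and $B$ lies in $\ZZ_{50}$.
\end{enumerate}
Conversely, every nodal sextic of defect zero in one of these families has
$T_p(\resx)\ne0$ for the corresponding prime.
\end{theorem}

In particular, the theorem applies to all sextics with Du Val singularities.

\begin{corollary}\label{eight}
The closure of the set of sextics with $X$ terminal and $T(\resx)\ne0$ has
exactly eight irreducible components.
\end{corollary}

\begin{remark}
The converse in Theorem \ref{Result} needs the assumption on the defect. The
$(n+1)$-nodal sextics of Proposition \ref{examples} belong to our families and
have $T(\resx)=0$.
\end{remark}

The proof uses the K3 surfaces lying over the planes in $\p^3$. The planes
over which a Brauer class of odd order $p$ vanishes form Noether--Lefschetz
surfaces in the dual space. We show that their degrees are divisible by $p^2$,
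and we use a Borcherds product to express the number of nodes through these
degrees. This determines the number of nodes and forces some of the surfaces
to be empty. The emptiness in turn forces each family to degenerate to one of
the blow ups in \eqref{table1}.

Several ingredients come from earlier work. Torsion was produced by partial
smoothing of nodal Calabi--Yau threefolds by T.\,Schimannek and his
collaborators, see \cite{Sc}. The blow ups we use belong to the classification
of weak Fano threefolds of Picard rank two \cite{CM,ACM}. Restricting the
Borcherds form to a sublattice is the method of \cite{BKPS,GHS}, and Borcherds
products were applied to Noether--Lefschetz numbers in \cite{MP}. Brauer
classes of odd order on K3 surfaces of degree two are studied in \cite{MSTV}.
Recovering a Fano threefold by deforming a cone goes back to \cite{Pi,CLM};
see also \cite{CD}.

Section \ref{sect_defect} reduces the problem to what we call minimal sextics.
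In Section \ref{sect_NL} we study their Noether--Lefschetz numbers, and in
Section \ref{sect_nodes} we count their nodes. The examples are constructed in
Section \ref{sect_examples} and characterized in Section \ref{sect_ext}.
Section \ref{sect_proof} finishes the proofs, and Section
\ref{sect_discussion} lists some open questions.

\section{Defect and minimal sextics}\label{sect_defect}

\subsection{Vanishing cycles}
Let $B$ be nodal, with set of nodes $\Sigma$. In this case we take for $\resx$
the blow up of the nodes. Let $\widehat X$ be a small analytic resolution,
with exceptional curves $C_x$. Let $X^{s}$ be a nearby smooth double solid; its
cohomology is torsion-free, with $b_2=1$ and $b_3=104$. The space $U$ is
homotopy equivalent to the complement of the vanishing spheres
$s_x\subset X^{s}$. So for $R=\Z$ or $\F_p$ there is an exact sequence
\begin{equation}\label{es}
0\to R\cdot H\to H^2(U,R)\to R^\Sigma\xrightarrow{\ \nu\ }H^3(X^{s},R)\to
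H^3(U,R)\to0.
\end{equation}
Here $\theta\in H^2(U,R)=H^2(\widehat X,R)$ is sent to $(\theta(C_x))_x$, and
$\nu$ sends $x$ to the class of the suitably oriented sphere $s_x$. By the
Gysin sequence of the exceptional quadrics, $T(\resx)$ is the torsion of
$H^3(U,\Z)=\operatorname{Coker}\nu$.

We use two known facts. First,
$d=\operatorname{rk}\ker\nu=h^1(\mathcal I_\Sigma(5))$, see \cite{Cl}. Second,
the nodes of a sextic impose independent conditions on sextics, see \cite{Kl}
and \cite{Ca}. Thus they can be smoothed independently, and the $n$-nodal
sextics form a smooth variety of codimension $n$.

\begin{defin}
A nodal sextic is \emph{$p$-minimal} if $d=0$ and the relations modulo $p$
among the $s_x$ are spanned by one relation, all of whose coefficients are
non-zero.
\end{defin}

This property is constant on the components of the variety of $n$-nodal
sextics.

\begin{lemma}\label{minimal}
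\begin{enumerate}
\item A $p$-minimal sextic has at most $52$ nodes.
\item A nodal sextic with $T_p(\resx)\ne0$ is a limit of $p$-minimal sextics.
\item If a nodal sextic is a limit of $p$-minimal ones, then the limits of
their nodes form the support of a relation modulo $p$. If moreover $d=0$, then
$T_p(\resx)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spheres $s_x$ are disjoint, so they span an isotropic subspace of
$H^3(X^{s},\Q)$. This gives (1). By \eqref{es}, we have $T_p(\resx)\ne0$ if and
only if the rank of $\nu$ drops modulo $p$. In that case some set of vanishing
cycles is independent over $\Q$ and dependent modulo $p$. Choosing a minimal
such set and smoothing the other nodes gives (2). Finally, a node has the same
vanishing cycle as the node it converges to, which gives (3).
\end{proof}

\subsection{Plane sections}
Let $X=\{y^2=f\}$ have isolated canonical singularities. For a linear form
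$\xi$ let $S_\xi$ be the preimage of the plane $\xi=0$, and let $S$ be a smooth
such surface. The residue $\omega_\xi$ of $\Omega/(y\xi)$, where $\Omega$ is
the Euler form, is a nowhere vanishing $2$-form on $S_\xi$. It is homogeneous
of degree $-1$ in $\xi$. We write $(\ ,\ )$ for \emph{minus} the intersection
form on $H^2(S,\Z)$, and put
\[
\Lambda=H^\perp\cong\langle2\rangle\oplus II_{18,2}.
\]
A \emph{root} is a vector $\delta$ with $(\delta,\delta)=2$. Expressions such
as $A\cdot H$ and $A^2$ keep their usual sign.

\begin{lemma}\label{Lefschetz}
The restriction $H^2(U,\F_p)\to H^2(S,\F_p)$ is injective. Restriction
identifies $\Cl(X)$ with the part of $H^2(S,\Z)$ invariant under the monodromy
of plane sections.
\end{lemma}
\begin{proof}
The pair $(U,S)$ is $2$-connected by the Lefschetz theorem
\cite[II.1.2]{GM}. Together with the Kummer sequence this gives injections
$\Cl(X)/m\to H^2(U,\Z/m)\to H^2(S,\Z/m)$ for all $m$. Since $\Cl(X)$ is finitely
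generated, it is a saturated sublattice of $H^2(S,\Z)$. By the invariant cycle
theorem, all invariant classes come from
$H^2(\resx,\Q)=\Pic(\resx)\otimes\Q$.
\end{proof}

\subsection{Terminal singularities}
Now let $X$ be terminal. Its singular points are compound Du Val. At such a
point the affine coordinates of $\p^3$ generate the maximal ideal up to
integral closure, so a general $S_\xi$ through the point is Du Val. Hence all
members $S_t$ of a general pencil $\ell$ are Du Val, and the Hodge bundle on
$\ell$ is $\OO(1)$. Let $R_t\subset\Lambda$ be the root system vanishing at
$t$. The polarized deformation space of $S_t$ is the germ of the period domain
modulo the Weyl group $W(R_t)$, see \cite{BW}. In particular, the local
monodromy $w_t$ lies in $W(R_t)$.

\begin{lemma}\label{nodal}
Let $X$ be terminal, $Y\to X$ a small $\Q$-factorialization, and
$\theta\in H^2(U,\F_p)$. There are arbitrarily small deformations $Y'\to X'$
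of $Y\to X$ such that $X'$ is a nodal sextic double solid and $\theta|_S$
extends to its smooth locus.
\end{lemma}
\begin{proof}
Put $N=\Cl(X)$, and let $\mathcal D$ be the period domain of $N^\perp$.

\emph{Step 1: $N\cap\Z R_t=0$.} For a tangent plane this is clear, since $w_t$
acts on $R_t$ by $-1$. Otherwise, a class in $N\cap\Z R_t$ is trivial on the
smooth part of a general plane section through a singular point. So it is
trivial on the preimage of a general line. A general pencil of such curves on
$S$ has only integral members, hence the class is zero.

\emph{Step 2: $w_t$ lies in the group $W_t$ generated by the reflections in
those roots of $R_t$ which are orthogonal to $N$ and killed by $\theta$.} The
variation of a relative cycle of the Milnor fibre is a boundary in $U$. So
$\theta$ kills $(w_t^{-1}-1)(\Z R_t)^\vee$. For an integral lift
$\tilde\theta$ of $\theta|_S$ this says that $(w_t-1)\tilde\theta\in p\Z R_t$.
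Let $v$ be a very general point of $\tilde\theta/p+N\otimes\mathbb R$. Then
$w_tv-v\in\Z R_t$. Stabilizers in an affine Weyl group are generated by
reflections, so $w_t$ is a product of reflections in roots $\delta$ with
$(v,\delta)\in\Z$, as claimed.

\emph{Step 3.} Near each $t$ the period map therefore lifts to the smooth germ
$\mathcal D/W_t$. Glue the products $\ell\times\mathcal D/W_t$ along the graphs
of these lifts. We obtain a germ of a manifold along a copy of $\ell$. It
carries a family of K3 surfaces extending the pencil on $Y$, because the
singularities of the members of this pencil correspond to the roots orthogonal
to $N$.

We claim that the normal bundle $\mathcal N$ of $\ell$ is globally generated,
that is, $H^0(\mathcal N^\vee(-1))=0$. By pulling differentials back to
$\mathcal D$, a section of $\mathcal N^\vee(-1)$ gives a bounded holomorphic
section $s$ of the Hodge bundle $\mathcal H^{1,1}$ of $N^\perp$. Pass to a
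finite Galois cover of $\ell$ over which the variation of Hodge structure
extends. The image of $s$ under the Higgs field is holomorphic and invariant,
so it descends to a section of $\OO(-1)\otimes\Omega^1_\ell$. Hence it is
zero. By the curvature formula, as in the proof of the theorem of the fixed
part, $|s|^2$ is then subharmonic, hence constant, and $s$ is flat. Since
$N^\perp$ has no invariant vectors, $s=0$.

\emph{Step 4.} By Kodaira's theorem and Step 3, a general small deformation of
the curve $\ell$ is transversal to the images of the hypersurfaces
$\delta^\perp$, $\delta\in R_t$, and avoids any given subset of codimension
two. It yields a deformation of the blow up of $Y$ in the base curve of the
pencil. All singularities are rational, so this blows down to a deformation
$Y'\to X'$.

By Step 1, non-proportional roots define different hypersurfaces in
$\mathcal D$. Thus each singular member of the new pencil on $X'$ has a single
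node. Near it $X'$ has equation $uv=z^2-g(t)$, where $g$ is
$(\omega,\delta)^2$ up to a unit. By transversality, $g$ has a simple zero if
the reflection in $\delta$ lies in $W_t$, and a double zero otherwise. So $X'$
is nodal. On its small resolution we get a Lefschetz pencil whose vanishing
cycles are all killed by $\theta$. Hence $\theta$ extends.
\end{proof}

\begin{corollary}\label{reduction}
If $X$ is terminal and $T_p(\resx)\ne0$, then $B$ is a limit of $p$-minimal
sextics.
\end{corollary}
\begin{proof}
We have $T(\resx)=\Br(\resx)\subset\Br(U)$. So some $\theta\in H^2(U,\F_p)$
does not lie in $\Cl(X)/p$. Take $X'$ as in Lemma \ref{nodal}, with smooth
locus $U'$. Its monodromy group contains that of $X$. By Lemma
\ref{Lefschetz}, the restriction of $H^2(U',\Z)$ to $S$ lies in $\Cl(X)$, and
so $\theta$ does not lift to $H^2(U',\Z)$. Thus $H^3(U',\Z)$ has $p$-torsion,
and Lemma \ref{minimal} applies.
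\end{proof}

\begin{lemma}\label{count}
Let $X$ be terminal and $\theta\in H^2(S,\F_p)$. Consider the nodal double
solids sufficiently close to $X$ such that $\theta$ extends to their smooth
locus. They all have the same number of nodes $x$ with $\theta(C_x)\ne0$.
\end{lemma}
\begin{proof}
Take a small disc in $\ell$ around a singular member $S_t$. Form the product
of the periods $(\omega,\delta)$ over all $\delta\in R_t$ with
$\theta(\delta)\neq0$. For a double solid as in the statement, with a general
pencil close to $\ell$, this product is a single-valued holomorphic function
on the disc. Its zeros are double and correspond to the nodes in question. On
the boundary circle it is close to the analogous product for $X$, which does
not vanish there. The argument principle finishes the proof.
\end{proof}

\section{Noether--Lefschetz numbers}\label{sect_NL}

In this section and the next one, $p$ is odd and $B$ is $p$-minimal with $n$
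nodes. By \eqref{es} there is a non-zero class $\theta\in H^2(U,\F_p)$, unique
up to a scalar, whose restriction to $S$ is orthogonal to $H$. It satisfies
$\theta(C_x)\ne0$ for all nodes. We view it as a non-zero element of
$\Lambda/p=\Lambda^\vee/p$.

We now take the surfaces $S_\xi$ inside $\widehat X$. They are smooth K3
surfaces outside the dual surface $B^\vee$ and a subset of codimension two. On
this open set the only algebraic roots of $\Lambda$ are the classes $\pm C_x$,
on planes through $x$. The monodromy is generated by reflections in the
vanishing cycles $\delta$ of tangent planes, and $\theta(\delta)=0$. By the
Pl\"ucker formula and Lemma \ref{minimal},
\[
\deg B^\vee=150-2n\geqslant46.
\]

No period $(\omega_\xi,D)$ with $0\ne D\in\Lambda^\vee$ vanishes identically.
Otherwise all monodromy translates of $D$, and hence all vectors
$(D,\delta)\delta$, would be algebraic on $S$. As $H$ is ample on $S$, this
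gives $(D,\delta)=0$ for all $\delta$. Then $D$ is invariant, contrary to Lemma
\ref{Lefschetz} and $d=0$.

\begin{defin}
Consider the sum of the divisors $(\omega_\xi,D)=0$ over all
$D\in\Lambda^\vee$ with
\[
D\equiv\theta\pmod p,\qquad 2(D,D)=k.
\]
It is an effective algebraic divisor on the open set above. We denote by
$a(\theta,k)$ the degree of its closure. By the Hodge index theorem
$a(\theta,k)=0$ for $k\leqslant0$.
\end{defin}

\begin{lemma}\label{divisibility}
The number $a(\theta,k)$ is divisible by $p^2$. If $k$ is odd, it is also even.
\end{lemma}
\begin{proof}
Let $\Pi$ be a component of the divisor. Finitely many classes $D$ contribute
to it, and the monodromy along $\Pi$ permutes them. Each orbit gives a smooth
projective surface $G$, generically finite over $\Pi$, on which $D$ is
single-valued. The orbit contributes to $a(\theta,k)$ a multiple of $\tau^2$,
where $\tau\in H^2(G,\Z)$ is the pull-back of the class of a plane. So it
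suffices to prove both claims for $\tau^2$.

Let $\alpha\in\Br(\resx)=T(\resx)$ be the image of $\theta$. It has order $p$.
Put $K=\C(G)$, and let $S_K$ be the generic K3 surface over $G$. The preimage
of a general line in $\p^3$ cuts out on $S_K$ a zero-cycle of degree two. The
class $\alpha$ vanishes on this cycle, since complex curves have trivial
Brauer group. The existence of the cycle also implies that the Galois
invariant class $4D$ is represented by a line bundle over $K$. As
$D\equiv\theta$, the Hochschild--Serre spectral sequence shows that
$\alpha|_{S_K}$ comes from a $p$-torsion class $\beta\in\Br(K)$. Restricting
to the zero-cycle and taking the norm, we get $2\beta=0$. Hence
$\alpha|_{S_K}=0$.

Let $\mathcal S$ be a resolution of the closure of $S_K$ in $\resx\times G$.
Then $\alpha$ vanishes in $\Br(\mathcal S)$, and so in $H^3(\mathcal S,\Z)$.
By the projection formula, $\alpha\cup[\mathcal S]=0$ in
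$H^5(\resx\times G,\Z)$. The class $[\mathcal S]$ is the sum of $\tau$ and a
class from $\resx$. By the K\"unneth formula,
\[
\alpha\otimes\tau=0\quad\text{in}\quad H^3(\resx,\Z)\otimes H^2(G,\Z).
\]
So $\tau$ is divisible by $p$ modulo torsion, and $p^2$ divides $\tau^2$.

Now let $k$ be odd. Then $D+H/2$ is an integral class of degree $1$. For a
general $b\in B$, the planes through $b$ define a divisor of class $\tau$ on
$G$. Let $\Delta$ be the normalization of one of its components, of degree
$m>0$. It is enough to show that $m$ is even. Let
$\mathcal S_\Delta\subset X\times\Delta$ be the family of plane sections, with
projection $q$ to $X$. By Tsen's theorem it contains a Weil divisor $E$ of
degree $1$ on the fibres. Let $C\subset X$ be the preimage of a general line
through $b$. The cycle $q^*C$ consists of $m$ copies of $C$ lying in fibres and
of the section $b\times\Delta$ taken twice. It lies in the smooth locus of
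$\mathcal S_\Delta$, because the tangent plane at $b$ is not in $\Pi$. Hence
$q_*E\cdot C\equiv m\pmod2$. But $\Cl(X)=\Z H$ and $H\cdot C=2$.
\end{proof}

For $\eta\in E_7/p=E_7^\vee/p$, let $n(\eta)$ be the number of positive roots
$\rho$ of $E_7$ with $(\rho,\eta)\ne0$ in $\F_p$.

\begin{proposition}\label{Borcherds}
If $(\eta,\eta)=-(\theta,\theta)$ in $\F_p$ and $n(\eta)\geqslant33$, then
\begin{equation}\label{formula}
n=n(\eta)+\sum_{j=1}^{(p-1)/2}\ \sum_{\lambda\in E_7^\vee,\ \lambda\equiv j\eta}
a\bigl(j\theta,\ 4p^2-2(\lambda,\lambda)\bigr).
\end{equation}
In particular, $n\geqslant n(\eta)$ and $n\equiv n(\eta)\pmod{p^2}$.
\end{proposition}
\begin{proof}
The vectors of integral square in $\Lambda^\vee\oplus E_7^\vee$ form an even
unimodular lattice $L_0$ of signature $(26,2)$. Lift $\theta+\eta$ to
$\zeta\in L_0$ with $2p^2\mid(\zeta,\zeta)$, and take the Kneser neighbour
\[
L=\{v\in L_0\mid(v,\zeta)\equiv0\bmod p\}+\Z\,\zeta/p.
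\]
It is even, unimodular and independent of the lift. So the monodromy group,
acting trivially on $E_7$, preserves it.

The Borcherds form is a holomorphic function on the cone over the period
domain of $L$. It is homogeneous of degree $-12$ and invariant up to sign
under the isometries preserving the domain. Its divisor is the sum of the
hyperplanes $\rho^\perp$ over the pairs $\pm\rho$ of roots of $L$; see
\cite{BKPS}. The roots of $L$ orthogonal to $\Lambda$ are the roots of $E_7$
killed by $\eta$, and they form $63-n(\eta)$ pairs. Divide the Borcherds form
by the corresponding linear functions, evaluate at $\omega_\xi$, and take the
square. The result is single-valued, and it is bounded near general points of
$B^\vee$. So it is a non-zero polynomial $P(\xi)$ of degree $150-2n(\eta)$.

The vanishing cycles $\delta$ are roots of $L$, so $P$ vanishes on $B^\vee$.
The multiplicity is one, because $\deg P\leqslant84<2\deg B^\vee$.

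A root in $L\cap L_0$ gives no other component of the divisor of $P$. Indeed,
its projection $v$ to $\Lambda^\vee$ would be algebraic, with $(v,v)=2$ or
$1/2$. In the first case $v=\pm C_x$, which is not in $L$ as
$\theta(C_x)\ne0$. In the second case $v+H/2$ is isotropic of degree $1$,
which is impossible as $|H|$ has no base points.

Up to sign, the other roots of $L$ are exactly the vectors $(D+\lambda)/p$ with
\[
D\equiv j\theta,\qquad\lambda\equiv j\eta,\qquad
(D,D)+(\lambda,\lambda)=2p^2,\qquad 1\leqslant j\leqslant(p-1)/2.
\]
Thus $\deg P-\deg B^\vee$ is twice the sum in \eqref{formula}.
\end{proof}

\section{Nodes of minimal sextics}\label{sect_nodes}

We need the following standard fact, cf.\ \cite{MSTV}.

\begin{lemma}\label{orbits}
The monodromy group of the family of all smooth sextic double planes is
transitive on the non-zero $\theta\in\Lambda/p$ with given $(\theta,\theta)$.
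\end{lemma}
\begin{proof}
By the Torelli theorem this group contains the Eichler transvections of
$\Lambda$. Their reductions generate the commutator subgroup of
$O(\Lambda/p)$, which is transitive on these sets.
\end{proof}

\begin{proposition}\label{numbers}
If $p$ is odd and $B$ is $p$-minimal, then $(p,(\theta,\theta),n)$ is given by
a column of the following table. Moreover, $a(\theta,k)=0$ for the number $k$
in that column.
\[
\begin{array}{c|cccc}
p&3&3&3&5\\
(\theta,\theta)&1&2&0&0\\
n&42&42&45&50\\\hline
k&17&28&24&65
\end{array}
\]
\end{proposition}

We call $k$ the \emph{type} of $B$.

\begin{proof}
We use Proposition \ref{Borcherds} and the bound $n\leqslant52$ throughout. Let
$\varpi_i$ be the fundamental weights of $E_7$, numbered as in Bourbaki. Then
\[
\begin{array}{c|cccccc}
i&1&2&3&4&5&6\\\hline
(\varpi_i,\varpi_i)&2&7/2&6&12&15/2&4\\
n(\varpi_i)\text{ for }p=5&33&42&47&53&50&42\\
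n(\varpi_i)\text{ for }p=3&33&42&45&45&45&42
\end{array}
\]
and $(\varpi_1,\varpi_2)=2$, $(\varpi_2,\varpi_6)=3$, $(\varpi_5,\varpi_7)=5/2$.

\emph{Case $p\geqslant7$.} At least $p^6-p^3$ non-zero vectors $\eta$ have the
required square, and at most $p^5+p^3$ of them are orthogonal to a given root.
So one of them kills at most $63(p^2+1)/(p^3-1)<10$ positive roots. Then
$n\geqslant n(\eta)\geqslant54$, a contradiction.

\emph{Case $p=5$.} We may rescale $\theta$. If $(\theta,\theta)$ is a
non-square, then $\eta=\varpi_4$ gives $n\geqslant53$. If it is a non-zero
square, then $\varpi_6$ and $\varpi_3$ give $42\equiv47\pmod{25}$. Hence
$(\theta,\theta)=0$. Now $\eta=2\varpi_5$ gives $n=50$, and all terms of the
sum in \eqref{formula} vanish. The term with $\lambda=2\varpi_5-5\varpi_7$ is
$a(\theta,65)$.

\emph{Case $p=3$, $(\theta,\theta)=0$.} Taking $\eta=\varpi_3$ we get $n=45$,
and all terms vanish. The term with $\lambda=\varpi_3$ is $a(\theta,24)$.

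\emph{Case $p=3$, $(\theta,\theta)=1$.} Taking $\eta=\varpi_2$ we get $n=42$ or
$51$. Suppose $n=51$. Then exactly one $\lambda$ contributes to
\eqref{formula}, and it contributes $9$. This $\lambda$ is the only vector of
its length in its class modulo $3$. So it is fixed by the stabilizer $W(A_6)$
of $\varpi_2$, and hence is a multiple of $\varpi_2$. Since
$(\lambda,\lambda)<18$, it equals $\varpi_2$ or $-2\varpi_2$. The second vector
has the same length as $-2\varpi_2+3\varpi_6$. The first one gives
$a(\theta,29)=9$, contrary to Lemma \ref{divisibility}. Thus $n=42$ and all
terms vanish. The term with $\lambda=\varpi_2-3\varpi_1$ is $a(\theta,17)$.

\emph{Case $p=3$, $(\theta,\theta)=2$.} By Lemma \ref{orbits} we may assume
that $\theta$ generates the summand $\langle2\rangle$ modulo $3$. Its kernel
$\Lambda_\theta\subset\Lambda$ is then $\langle18\rangle\oplus II_{18,2}$, the
primitive lattice of a K3 surface of degree $18$. Take a general pencil $\ell$.
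The monodromy is generated by reflections in roots of $\Lambda_\theta$, so it
acts trivially on the discriminant group. Over $\ell\setminus B^\vee$ the
lattice $\Lambda_\theta$ has no algebraic roots. At a point of
$\ell\cap B^\vee$ it has exactly one pair $\pm\delta$ of them, and
$(\omega,\delta)^2$ has a simple zero.

By the Torelli theorem and the surjectivity of the period map, this variation
of Hodge structure comes from a fibration $Y\to\ell$ in K3 surfaces of degree
$18$. The threefold $Y$ is smooth and projective, and there are $150-2n$
singular fibres, each with one node. A very general fibre $F$ has Picard rank
one, so $Y$ has Picard rank two. The Hodge bundle is still $\OO(1)$. Therefore
$-K_Y\sim F$ and $K_Y^2\equiv0$.

Consider a $K_Y$-negative extremal contraction $Y\to V$, and use Mori's
classification of such contractions (see \cite{IP}). No surface is mapped to a
point, since $K_Y^2\equiv0$. The contraction is not a conic bundle, since $F$
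has no involutions. So it is the blow up of a smooth curve $\Gamma$ in a smooth
Fano threefold of Picard rank one. Write $-K_V=rA$, where $A$ generates
$\Pic(V)$. Then $rA^3=A^2\cdot F$ is $18$ times a square. By Iskovskikh's
classification \cite{IP}, we have $r=1$, $A^3=18$ and $\chi_{\rm top}(V)=0$.
Intersecting $K_Y^2$ with $A$ and with the exceptional divisor gives
$\deg\Gamma=18=2g(\Gamma)-2$. Hence
\[
48-(150-2n)=\chi_{\rm top}(Y)=-18,
\]
and $n=42$. Now \eqref{formula} with $\eta=\lambda=\varpi_6$ gives
$a(\theta,28)=0$.
\end{proof}

\section{Construction of examples}\label{sect_examples}

\subsection{K3 surfaces of Picard rank two}
Let $N_k$ be the lattice with basis $H,A$ and with $H^2=2$, $H\cdot A=e$,
$A^2=h$, where
\[
(k,e,h)=(17,5,4),\quad(28,6,4),\quad(24,6,6),\quad(65,9,8).
\]
If $M=lH+mA$, then
\begin{equation}\label{disc}
(H\cdot M)^2-2M^2=km^2.
\end{equation}
So $N_k$ has no isotropic vectors and no roots orthogonal to $H$. Let $S$ be a
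K3 surface with $\Pic(S)=N_k$ and $H$ ample. Such surfaces have 18 moduli. They
are smooth double planes, and we denote the covering involution by $\sigma$.
Put $D=A-eH/2\in\Lambda^\vee$, so that $2(D,D)=k$.

For $k=24$ and $28$, reducing \eqref{disc} modulo $3$ and $7$ shows that $S$
has no $(-2)$-curves. For $k=17$ and $65$ the effective $(-2)$-classes of least
degree are $C=2A-H$ and $\sigma C$; this degree is $8$ and $16$ respectively.
So these are the two $(-2)$-curves of $S$. In all cases $A$ is ample. As $S$
has no elliptic curves, $A$ embeds it as a complete intersection of type
$(4)$, $(2,3)$ or $(2,2,2)$, see \cite{SD}.

\subsection{Extensions}
Let $M$ be ample on $S$. An \emph{extension} of $(S,rM)$ is a normal projective
threefold containing $S$ as an ample Cartier divisor with normal bundle $rM$.
Giving an extension is the same as giving a smooth formal threefold along $S$
with this normal bundle. Indeed, on such a formal threefold $M$ extends
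uniquely to an $r$-th root of $\OO(S)$. Let $z$ be the equation of $S$. Since
$H^1(S,jM)=0$ for all $j$, the section ring of the root reduces modulo $z$ to
the section ring of $M$. The extension is its projective spectrum.

Thus extensions are obtained by adding multiples of a variable $z$ of weight
$r$ to the equations of $S$. The extensions of $(S,H)$ are sextic double
solids. For $r\geqslant2$ the extensions of $(S,rA)$ other than the cone are as
follows. Here $F,Q,Q_i$ are the equations of $S$, and $c,l,q$ denote forms of
degree $0,1,2$.
\begin{equation}\label{ci}
\begin{array}{c|l|c|l}
(h,r)&\text{equations}&\text{parameters}&\text{general member}\\\hline
(4,2)&F+zq+cz^2&10&\text{smooth quartic double solid}\\
(4,3)&F+zl&3&\text{singular}\\
(4,4)&F+cz&0&\p^3\\
(6,2)&Q+cz,\ F+zl&5&\text{smooth cubic}\\
(6,3)&Q,\ F+cz&0&\text{smooth quadric}\\
(8,2)&Q_i+c_iz,\ i=1,2,3&2&\text{smooth of type }(2,2)
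\end{array}
\end{equation}
The quadric is smooth because a ruling by planes would cut out elliptic curves
on $S$.

Let $V$ be an extension of $(S,rM)$ and $\Gamma\in|rM-H|$. In the blow up of
$V$ along $\Gamma$, the proper transform of $S$ has normal bundle $H$. Its
formal neighbourhood defines a sextic double solid, which we denote by
$X(V,\Gamma)$.

\subsection{Counting the nodes}
We consider six cases. The first four are the rows of \eqref{table1}, and the
last two will have to be excluded in Section \ref{sect_proof}.
\begin{equation}\label{table2}
\begin{array}{c|c|c|c|c|c|l}
k&(h,r)&g(\Gamma)&\sum1&\sum m_x^2&\sum m_x^3&(n_1,n_2,\dots)\\\hline
17&(4,2)&0&43&51&69&(42,0,1)\\
28&(4,4)&10&43&84&146&(31,11,1)\\
24&(6,2)&2&46&72&114&(39,6,1)\\
65&(8,2)&0&51&195&521&(25,16,9,0,1)\\\hline
17&(4,4)&14&39&51&67&(35,4)\\
24&(6,3)&11&42&72&112&(32,10)
\end{array}
\end{equation}
In each case $rA-H$ is ample or equals $C$. So a general $\Gamma$ is smooth,
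and $\dim|\Gamma|=g(\Gamma)$. By \eqref{ci}, in the first four cases the pairs
$(V,\Gamma)$ for a fixed $S$ form an irreducible family of dimension $10$,
$10$, $7$, $2$. This number equals $52-n$, with $n$ as in Proposition
\ref{numbers}.

Take $V$ and $\Gamma$ smooth, and let $Y$ be the blow up. Then $S\in|-K_Y|$,
and $-K_Y$ is big and has no base points. The anticanonical contraction
$Y\to X(V,\Gamma)$ is small, since $\Pic(Y)\to\Pic(S)$ is injective. So
$X(V,\Gamma)$ is terminal. A small deformation of $Y$ is again such a blow up.
Hence by Lemma \ref{nodal} we may assume that $X(V,\Gamma)$ is nodal. This is
an open condition, and $V$ and $\Gamma$ deform together with $S$. Thus we can
have at the same time that $S$ is very general with $\Pic(S)=N_k$.

Put $m_x=A\cdot C_x>0$, where $C_x\subset Y$ is the curve over a node $x$. Let
$n_m$ be the number of nodes with $m_x=m$.

\begin{lemma}\label{flops}
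The last four columns of \eqref{table2} are correct. In the first four cases,
smoothing the node with $m_x=p$ gives a $p$-minimal sextic of type $k$ with
$T(\resx)\cong\Z/p$.
\end{lemma}
\begin{proof}
We claim that
\[
\sum_x1=53-h^{1,2}(V)-g(\Gamma),\qquad\sum_xm_x^2=3k,\qquad
\sum_xm_x^3=e^3-3eh+2h/r.
\]
The first formula follows from $\chi_{\rm top}(Y)=-100+2\sum1$. For the second,
let $\widetilde B\in|3H|$ be the preimage in $Y$ of the ramification divisor.
It is the minimal resolution of $B$. Since $A+\sigma^*A\sim eH$, we have
$2A\sim eH-\sum m_xC_x$ on $\widetilde B$. Taking squares gives
$12h=6e^2-2\sum m_x^2$. For the third, the covering involution is the flop of
$Y$ in all the curves $C_x$. Hence $(eH-A)^3=A^3-\sum m_x^3$, where $A^3=h/r$.

The three sums determine
\[
\sum_x(3m_x^3-7m_x^2+4)=22n_3+84n_4+204n_5+400n_6+\dots
\]
Its values in the six cases are $22,22,22,402,0,0$. This gives the last column,
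except that for $k=65$ there is one more solution, $(24,20,3,4)$.

The group $H^3(Y,\Z)$ is torsion-free. So by \eqref{es} the vanishing cycles
span a saturated lattice, with the single relation $\sum m_xs_x=0$. If a prime
$p$ divides some $m_x$, then smoothing all nodes with $p\mid m_x$ gives a
$p$-minimal sextic. The extra solution would give a $3$-minimal sextic with 48
nodes, contrary to Proposition \ref{numbers}.

In the first four cases only one node is smoothed, and it has $m_x=p$. The
remaining cycles span a sublattice of index $p$, so $T(\resx)\cong\Z/p$. The
class $\theta$ is $D\bmod p$. Thus $(\theta,\theta)=k/2$ in $\F_p$, and the type
is $k$.
\end{proof}

\section{Double solids of defect one}\label{sect_ext}

In this section $S$ is very general with $\Pic(S)=N_k$, and $n$ is the number
corresponding to $k$ in Proposition \ref{numbers}.

\begin{lemma}\label{high}
Let $M\in N_k$ be primitive and ample, with $M^2\geqslant16$ and $M^2\ne22$.
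Suppose that $(S,rM)$ has an extension $V$ with canonical singularities,
$S\in|-K_V|$ and $\Cl(V)\cong\Z$. Then $r=1$ and $M^2\leqslant18$. Such
extensions depend on at most three parameters.
\end{lemma}
\begin{proof}
Suppose that, as $S$ varies, the pairs $(V,S)$ fill an irreducible family with
$18+w$ moduli. The section ring of $rM$ is generated in degree one \cite{SD},
so $-K_V$ is very ample. The theorem of \cite{RS} says that a normal threefold
in projective space with $\omega(1)$ globally generated has the same class
group as its very general hyperplane section. So a very general
$S'\in|-K_V|$ has Picard rank one. The pairs $(V,S')$ therefore have at least
$19+w$ moduli, and they dominate the moduli space of K3 surfaces of degree
$M^2$. Hence for a general such surface $(S',M)$, the pair $(S',rM)$ has a
$w$-dimensional family of extensions other than the cone.

By \cite{Pi}, these extensions are induced by the non-trivial $\C^*$-orbits in
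the part of weights $-r,-2r,\dots$ of the versal deformation of the cone over
$(S',M)$. Its tangent space in weight $-j\leqslant-2$ is
$H^0(N_{S'}(-j))$. This vanishes for general K3 surfaces of genus at least $7$,
see \cite{Kn}. In weight $-1$ it embeds in $H^1(T_{S'}(-M))$. By
\cite[5.2]{Be1} and Riemann--Roch, this space has dimension $4$ for $M^2=16$
and $3$ for $M^2=18$, and it vanishes for $M^2=20$ and $M^2\geqslant24$.
\end{proof}

\begin{proposition}\label{extensions}
Consider the extensions $X$ of $(S,H)$ with canonical singularities and
$\Cl(X)=\Pic(S)$. Apart from finitely many families with fewer than $52-n$
parameters, each of them is $X(V,\Gamma)$, where $V$ extends $(S,rA)$ and
$(k,h,r)$ is listed in \eqref{table2}. In the last two rows, $V$ is smooth and
$\Gamma$ is integral.
\end{proposition}
\begin{proof}
We use standard facts of the minimal model program \cite{KM}. Let $Y\to X$ be a
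small $\Q$-factorialization. Then $Y$ has Picard rank two, and $S\in|-K_Y|$
lies in its smooth locus. Let $\varphi\colon Y\to V$ be a $K_Y$-negative
extremal contraction. As $N_k$ has no isotropic vectors, $\dim V\geqslant2$. We
may apply $\sigma$ freely, since it extends to $X$.

\emph{Step 1: $\dim V=2$.} The map $S\to V$ has degree two. Its involution is
not symplectic, as $S$ has Picard rank two. Its invariant lattice is
$2$-elementary, and so has rank one. Hence $V=\p^2$. The class
$M=\varphi^*\OO(1)$ satisfies $M^2=2$ on $S$, and $M\ne H$. The preimage of a
general line is a ruled surface with Du Val singularities and with
$K^2=H\cdot M-4\leqslant8$. By \eqref{disc} the only possibility is $k=24$,
$H\cdot M=10$, and we may assume $M=2A-H$.

By the relative Kawamata--Viehweg theorem,
$\E=\varphi_*\OO_Y(A)$ equals $\varphi_*\OO_S(A)$. So $Y$ is birational to the
bundle $\p(\E)$, which depends only on $S$. Put
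$\mathcal G=\varphi_*\OO_Y(2A)$. The generically bijective map
$S^2\E\to\mathcal G$ commutes with the surjections of both sheaves onto
$\varphi_*\OO_S(2A)$. The kernel of the first surjection is $\OO$, by comparing
first Chern classes, and that of the second is $\OO(1)$. So $\mathcal G$ is a
push-out along a linear form on $\p^2$. This form determines
$H^0(Y,H)=H^0(\mathcal G(-1))$ as a linear system on $\p(\E)$, and hence
determines $X$. We get at most two parameters, while $52-n=7$.

\emph{Step 2: $\varphi$ is not small.} From now on $\varphi$ is birational. We
have $R^1\varphi_*\OO_Y(-S)=R^1\varphi_*\omega_Y=0$. So $\bar S=\varphi(S)$ is
normal, and $S\to\bar S$ is an isomorphism or contracts a $(-2)$-curve. If all
fibres have dimension at most one, the same vanishing gives
$H\cdot C'\leqslant1$ for every contracted smooth rational curve $C'$. In that
case $S\cong\bar S$.

Suppose that $\varphi$ is small, and let $S^+$ be the transform of $S$ on the
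flip $Y^+$. The pair $(Y^+,S^+)$ is purely log terminal, so $S^+$ is normal. It
contains the flipped curves, since it is negative on them. By adjunction, the
pull-back of $K_{\bar S}$ is $K_{S^+}$ plus an effective divisor. This is
impossible, because $\bar S$ is smooth.

\emph{Step 3: $\varphi$ is a blow up.} Let $E$ be the exceptional divisor.
Write $\varphi^*\bar S=S+aE$, and put $\Gamma=aE|_S$. If $\varphi(E)$ is a
curve, then $S\cong\bar S$ and $\Gamma$ has irreducible support. If
$\varphi(E)$ is a point, we may assume that $\Gamma=bC$, where
$b=H\cdot C/2\in\{4,8\}$.

The pair $(V,\bar S)$ is purely log terminal. Its different is zero, because
$K_V+\bar S$ and $K_{\bar S}$ are trivial. So $V$ is smooth along $\bar S$
outside a finite set. The restriction $K_V|_{\bar S}$ is Cartier; at the node
of $\bar S$ this holds because $b$ is an integer. So the local index one cover
of $K_V$ splits over $\bar S$ outside a point. But the preimage of $\bar S$ in
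this cover is normal, hence locally irreducible. Thus the cover is trivial, and
$\bar S\sim-K_V$ is Cartier.

The ideal $\varphi_*\OO_Y(-aE)$ is the preimage of
$\varphi_*\OO_S(-\Gamma)\subset\OO_{\bar S}$, since $R^1\varphi_*\OO_Y=0$. Over
$V$ the divisor $-aE$ is equivalent to $H$, so it is relatively ample and
relatively generated. Therefore $Y$ is the normalized blow up of this ideal.

\emph{Step 4: $\Gamma$ is not reduced.} Let $t$ be a local equation of
$\bar S$. Suppose first that $\varphi(E)$ is a curve and $\Gamma=b\Gamma_0$ with
$b\geqslant2$. Then $Y$ has local equation $tu=\gamma^b$, so it is singular
along a copy of $\Gamma_0$. This copy is contracted in $X$, whose singularities
are isolated and rational. So $\Gamma_0\cong\p^1$, and we may assume
$\Gamma_0=C$. Near $S$, the blow up of $bC$ is the blow up of $(b-1)C$ followed
by the blow up of $C$.

If $\varphi(E)$ is a point, then $V$ has local equation $q(x_1,x_2,x_3)=g(t)$,
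with $q$ a non-degenerate quadratic form and $g(0)=0$. The ideal is
$(t)+(x_1,x_2,x_3)^b$. For any exponent $c\geqslant2$ in place of $b$, the
normalized blow up near $S$ is smooth, with charts of the form
\[
t=x_1^ct',\quad x_2=x_1x_2',\quad x_3=x_1x_3',\qquad
q(1,x_2',x_3')=g(x_1^ct')/x_1^2.
\]
Passing from $c=b-1$ to $c=b$ is again the blow up of $C=\{x_1=t'=0\}$.

In both cases the formal neighbourhood of $S$ in $Y$ is obtained by blowing up
$C$ in a formal neighbourhood with normal bundle $H+C=2A$. So $X=X(V',C)$ for
an extension $V'$ of $(S,2A)$. This is the first or the fourth row of
\eqref{table2}.

\emph{Step 5: $\Gamma$ is integral.} Now $V$ is an extension of
$(S,H+\Gamma)$ and $X=X(V,\Gamma)$. As in Lemma \ref{Lefschetz}, the group
$\Cl(V)$ embeds in $\Pic(S)$, so it is cyclic. Let $M$ be its ample generator,
and write $H+\Gamma=rM$. The classes $M$ and $E$ generate $\Cl(Y)=N_k$, so
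$H,M$ is a basis of $N_k$. By \eqref{disc}, either we may assume $M=A$, or
$M^2\geqslant28$, or $(k,M^2)$ is $(17,16)$, $(28,18)$ or $(24,20)$.

If $M^2\geqslant16$, then Lemma \ref{high} leaves only $(17,16)$ and $(28,18)$
with $r=1$. There $\dim|\Gamma|=3$, so we get at most $6$ parameters, while
$52-n=10$. If $M=A$, then $\Gamma^2\geqslant-2$ gives $r\geqslant2$, and
$r\geqslant3$ for $k=28$. The cone is not canonical, so $V$ is listed in
\eqref{ci}. The only case missing from \eqref{table2} is $(h,r)=(4,3)$. It
gives $3+5$ parameters for $k=17$ and $3+2$ for $k=28$, again fewer than $10$.
\end{proof}

\section{Proof of Theorem \ref{Result}}\label{sect_proof}

\begin{proposition}\label{irreducible}
For each $k\in\{17,28,24,65\}$, the minimal sextics of type $k$ form an
irreducible variety.
\end{proposition}
\begin{proof}
Fix a very general $S$ with $\Pic(S)=N_k$ and a nodal double solid
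$X(V,\Gamma)$ from the corresponding row among the first four of
\eqref{table2}. Let $B_0$ be its branch surface. Let $\ZZ$ be any irreducible
component of the variety of minimal sextics of type $k$. We will show that
$B_0$ lies in the closure of $\ZZ$.

\emph{Step 1: degeneration.} Write a sextic form as
$f=f_6+tf_5+\dots+t^6f_0$, where the $f_i$ are forms in $x_1,x_2,x_3$. Let
$\mathcal M$ be the variety of pairs $(f_6,\theta)$, where $f_6$ defines a
smooth double plane and $\theta\in\Lambda/p$ is a non-zero class on it with
$(\theta,\theta)=k/2$. By Lemma \ref{orbits} it is irreducible, of dimension 28.

The forms $f$ defining members of $\ZZ$, together with their classes $\theta$,
give a subvariety of $\mathcal M\times\C^{56}$ of pure dimension $84-n$. Let
$\mathcal P$ be an irreducible component of its closure. The tangent space at a
general point is $H^0(\mathcal I_\Sigma(6))$. It surjects onto the ternary
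sextics, because $H^1(\mathcal I_\Sigma(5))=0$. So $\mathcal P$ dominates
$\mathcal M$. Moreover, $\mathcal P$ is invariant under the four-dimensional
group of substitutions $x_i\mapsto x_i+a_it$, $t\mapsto ct$. Letting $c\to0$, we
see that it contains $\mathcal M\times\{0\}$.

Therefore the fibre of $\mathcal P$ over $(S,D\bmod p)$ is non-empty. Let
$\mathcal P_0$ be one of its components. Then $\dim\mathcal P_0\geqslant56-n$, so
$\mathcal P_0$ gives a family of extensions of $(S,H)$ with at least $52-n>0$
parameters.

\emph{Step 2: the class group.} Let $X$ be a member of $\mathcal P_0$ other
than the cone. It has isolated singularities, since $S$ is smooth. A normal
Gorenstein Fano threefold whose non-rational locus is finite and non-empty is a
cone \cite{Is}. So $X$ is canonical.

The period $(\omega_\xi,D)$ on $X$ vanishes at the plane $t=0$. On nearby
members of $\ZZ$ this period has no zeros near that plane, because
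$a(\theta,k)=0$ by Proposition \ref{numbers}. By Hurwitz's theorem it vanishes
identically on $X$. So every monodromy translate of $D$ is algebraic on $S$,
and hence equals $\pm D$. A loop of smooth plane sections of $X$ persists on
nearby members of $\ZZ$, so it fixes $\theta=D\bmod p$. As $p$ is odd, $D$ is
invariant. By Lemma \ref{Lefschetz} we get $\Cl(X)=\Pic(S)$.

\emph{Step 3: the last two rows of \eqref{table2} do not occur.} Suppose that
$X=X(V,\Gamma)$ belongs to one of them, with $V$ smooth and $\Gamma$ integral.
The blow up of $\Gamma$ has isolated singularities of the form $tu=\gamma$, and
its anticanonical contraction is small. So $X$ is terminal. By smoothing
$\Gamma$ and applying Lemmas \ref{nodal} and \ref{flops}, we find nodal double
solids arbitrarily close to $X$ to which $\theta$ extends. They have $39$ nodes
with $\theta(C_x)\ne0$ if $k=17$, and $42$ such nodes if $k=24$. For the nearby
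members of $\ZZ$ these numbers are $42$ and $45$. This contradicts Lemma
\ref{count}.

\emph{Step 4: conclusion.} By Proposition \ref{extensions}, a general member of
$\mathcal P_0$ belongs to the same row of \eqref{table2} as $B_0$. The
extensions in this row form an irreducible family with at most $52-n$
parameters. As $\mathcal P_0$ is closed, it contains all of them. So $B_0$ lies
in the closure of $\ZZ$.

Up to a scalar there is only one relation modulo $p$ among the $n+1$ vanishing
cycles of $B_0$. Let $w$ be its support, so that $|w|=n$. By Lemma
\ref{minimal}, the members of $\ZZ$ near $B_0$ keep exactly the nodes in $w$.
The sextics near $B_0$ which keep these nodes form a smooth germ of codimension
$n$. Hence $\ZZ$ is dense in this germ, and so it is unique.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
This follows from Lemma \ref{flops} and Proposition \ref{irreducible}. The
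families $\ZZ_{42},\ZZ'_{42},\ZZ_{45},\ZZ_{50}$ are the closures of the
varieties of minimal sextics of types $17,28,24,65$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Result}]
By Corollary \ref{reduction}, the surface $B$ is a limit of $p$-minimal
sextics. For $p=2$ apply Theorem \ref{Kuz} to them. For odd $p$ apply
Propositions \ref{numbers} and \ref{irreducible}.

A general member of each of the eight families is minimal for the corresponding
prime. For $p=2$ this follows from Theorem \ref{Kuz}, since even sets are the
relations modulo $2$ among the vanishing cycles \cite{En}. So the converse
follows from Lemma \ref{minimal}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{eight}]
It remains to see that no family contains another. Suppose that a general
member of a family with invariants $(p,n)$ lies in a family with invariants
$(p',n')$. By Lemma \ref{minimal}(3) it has a relation modulo $p'$ supported on
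$n'\leqslant n$ nodes. If $p=2$, then $n'\leqslant40$, so $p'=2$. If $p$ is odd,
then $d=0$ and $T(\resx)\cong\Z/p$, so again $p'=p$. Minimality now gives
$n'=n$. Finally, $\ZZ_{42}$ and $\ZZ'_{42}$ have the same dimension, and their
general members have different types.
\end{proof}

\section{Discussion}\label{sect_discussion}

\subsection*{Equations}
The families with odd torsion were described by smoothing, and explicit
equations like those of Theorem \ref{Kuz} would be desirable. For $p=3$ there
are three natural candidates, although we have not proved that they give our
families. The first is $y^2=q^3+aq+b$, where $q$ is a quadric and $a,b$ are the
suitably normalized Aronhold invariants of a web of plane cubics. The second is
a linear section of the double cover of $\p^{13}$ branched along the sextic dual
to the adjoint variety of $G_2$. The third is a linear section of the moduli
space of rank three bundles with trivial determinant on a curve of genus two.
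We know no candidate for $\ZZ_{50}$.

\subsection*{Other singularities}
The converse in Theorem \ref{Result} is proved only for nodal sextics. At a
worse singular point a Brauer class on $U$ need not extend to a resolution. We
also do not know whether canonical singularities give further families. The
proof of Lemma \ref{nodal} does not apply to them in general, because a pencil
may then contain members which are not Du Val.

\begin{thebibliography}{MSTV}
\bibitem[ACM]{ACM} M.~Arap, J.~Cutrone, N.~Marshburn, \emph{On the existence of
certain weak Fano threefolds of Picard number two}, arXiv:1112.2611.
\bibitem[AM]{AM} M.~Artin, D.~Mumford, \emph{Some elementary examples of
unirational varieties which are not rational}, Proc. London Math. Soc. 25
(1972).
\bibitem[Be1]{Be1} A.~Beauville, \emph{Fano threefolds and K3 surfaces},
arXiv:math/0211313.
\bibitem[Be2]{Be2} A.~Beauville, \emph{A very general sextic double solid is
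not stably rational}, Bull. London Math. Soc. 48 (2016).
\bibitem[BKPS]{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev,
N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7
(1998).
\bibitem[BW]{BW} D.~Burns, J.~Wahl, \emph{Local contributions to global
deformations of surfaces}, Invent. Math. 26 (1974).
\bibitem[Ca]{Ca} F.~Catanese et al., \emph{Varieties of nodal surfaces, coding
theory and discriminants of cubic hypersurfaces}, arXiv:2206.05492.
\bibitem[CD]{CD} C.~Ciliberto, T.~Dedieu, \emph{K3 curves with index $k>1$},
arXiv:2012.10642.
\bibitem[CLM]{CLM} C.~Ciliberto, A.~Lopez, R.~Miranda, \emph{Projective
degenerations of K3 surfaces, Gaussian maps, and Fano threefolds}, Invent.
Math. 114 (1993).
\bibitem[Cl]{Cl} C.~H.~Clemens, \emph{Double solids}, Adv. Math. 47 (1983).
\bibitem[CM]{CM} J.~Cutrone, N.~Marshburn, \emph{Towards the classification of
weak Fano threefolds with $\rho=2$}, arXiv:1009.5036.
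\bibitem[En]{En} S.~Endrass, \emph{On the divisor class group of double
solids}, Manuscripta Math. 99 (1999).
\bibitem[GM]{GM} M.~Goresky, R.~MacPherson, \emph{Stratified Morse theory},
Springer, 1988.
\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek, G.~Sankaran, \emph{The Kodaira
dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007).
\bibitem[IKP]{IKP} A.~Iliev, L.~Katzarkov, V.~Przyjalkowski, \emph{Double
solids, categories and non-rationality}, arXiv:1102.2130.
\bibitem[Is]{Is} S.~Ishii, \emph{Quasi-Gorenstein Fano 3-folds with isolated
non-rational loci}, Compositio Math. 77 (1991).
\bibitem[IP]{IP} V.~Iskovskikh, Yu.~Prokhorov, \emph{Fano varieties},
Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem[Kl]{Kl} R.~Kloosterman, \emph{Nodal surfaces with obstructed
deformations}, Geom. Dedicata 190 (2017).
\bibitem[Kn]{Kn} A.~L.~Knutsen, \emph{Global sections of twisted normal bundles
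of K3 surfaces and their hyperplane sections}, arXiv:1811.09805.
\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.
\bibitem[Ku]{Ku} A.~Kuznetsova, \emph{Non-rational sextic double solids} (also
titled \emph{Sextic double solids with Artin--Mumford obstructions to
rationality}), arXiv:1901.05055.
\bibitem[MP]{MP} D.~Maulik, R.~Pandharipande, \emph{Gromov--Witten theory and
Noether--Lefschetz theory}, Clay Math. Proc. 18 (2013).
\bibitem[MSTV]{MSTV} K.~McKinnie, J.~Sawon, S.~Tanimoto,
A.~V\'arilly-Alvarado, \emph{Brauer groups on K3 surfaces and arithmetic
applications}, Progr. Math. 320 (2017).
\bibitem[Pi]{Pi} H.~Pinkham, \emph{Deformations of algebraic varieties with
$G_m$ action}, Ast\'erisque 20 (1974).
\bibitem[RS]{RS} G.~V.~Ravindra, V.~Srinivas, \emph{The Noether--Lefschetz
theorem for the divisor class group}, J. Algebra 322 (2009).
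\bibitem[SD]{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces},
Amer. J. Math. 96 (1974).
\bibitem[Sc]{Sc} T.~Schimannek, \emph{In search of almost generic Calabi--Yau
3-folds}, arXiv:2504.06115.
\end{thebibliography}

\end{document}
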